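# Optimal liquid crystal drops: open minimizers, absence of point defects, and uniqueness at small volume

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

A classical drop is a bounded Lipschitz open set $A\subset\mathbb R^3$ with a director $n\in H^1(A;\mathbb S^2)$. Its energy is
$$\mathcal F(A,n)=\int_A W(n,\nabla n)\,dx+\gamma\int_{\partial A}g(n,\nu)\,d\mathcal H^2,\qquad g(n,\nu)=1+\lambda(n\cdot\nu)^2,$$
where
$$2W=K_{11}(\operatorname{div}n)^2+K_{22}(n\cdot\operatorname{curl}n+q_0)^2+K_{33}|n\times\operatorname{curl}n|^2+K_{24}\big[\operatorname{tr}(\nabla n)^2-(\operatorname{div}n)^2\big].$$
The *classical problem* is to minimize $\mathcal F$ subject to $|A|=m$. We assume throughout that
$$K_{33}>0,\qquad 0<K_{24}<2\min\{K_{11},K_{22}\},\qquad q_0\in\mathbb R,\qquad\gamma>0,\qquad\lambda>-1. \tag{1}$$

To allow inner walls, let $X$ be the set of $u\in SBV(\mathbb R^3;\mathbb R^3)$ with $|u|\in\{0,1\}$ a.e., $\nabla u\in L^2$ and $\mathcal H^2(J_u)<\infty$. Put
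$$\Omega_u=\{|u|=1\},\qquad\Gamma_u=J_u\setminus\partial^*\Omega_u,\qquad X_m=\{u\in X:|\Omega_u|=m\}.$$
For $\psi\in C(\mathbb S^2\times\mathbb S^2)$ even in its second variable, set $\psi(0,\cdot)=0$ and
$$S_\psi(u;B)=\int_{J_u\cap B}\big[\psi(u^+,\nu)+\psi(u^-,\nu)\big]\,d\mathcal H^2,\qquad S_\psi(u)=S_\psi(u;\mathbb R^3).$$
The energy extends to $X$ by $\mathcal F(u)=\int_{\Omega_u}W(u,\nabla u)+\gamma S_g(u)$.

### Previous results

For the Dirichlet bulk energy, Lin and Poon [LP] proved existence among convex drops, and Li and Wang [LW] among outer-minimizing $M$-uniform domains. Geng and Lin [GL] treated a planar problem with tangential anchoring. For a constant director the optimal drop is a Wulff shape; see Virga [Vi]. On a fixed domain, minimizing directors are analytic outside a closed $\mathcal H^1$-null set [HKL], and point defects do occur.

The best result I know without geometric restrictions is due to Giacomini and Paparini [GP]. They assume $K_{24}<\min\{K_{11},K_{22}\}$ and $-\frac12\le\lambda\le1$. They prove that $\mathcal F$ has a minimizer in $X_m$, that minimizers are bounded, and that the minimum equals the infimum over smooth drops. (They also allow walls larger than $\Gamma_u$, which only increases the energy.) Their minimizer is a set of finite perimeter with an $SBV$ director. It is not shown to be open, and the classical problem is left unsolved.

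### New results

Define the relaxed surface density
$$\bar g(n,\nu)=g(n,\nu)-\begin{cases}\big(\sqrt\lambda\,|n\cdot\nu|-1\big)_+^2,&\lambda>1,\\ 0,&-\frac12\le\lambda\le1,\\ \big(\sqrt{-\lambda}\,|n\times\nu|-\sqrt{1+\lambda}\big)_+^2,&-1<\lambda<-\frac12.\end{cases}$$
Let $\bar{\mathcal F}$ be $\mathcal F$ with $g$ replaced by $\bar g$. In the range of [GP] we have $\bar{\mathcal F}=\mathcal F$, so the following theorem contains theirs.

**Theorem 1.** Assume (1) and let $m>0$. Then $\bar{\mathcal F}$ has a minimizer in $X_m$, and
$$\min_{X_m}\bar{\mathcal F}=\inf_{X_m}\mathcal F=\inf\big\{\mathcal F(A,n):A\text{ smooth and bounded},\ |A|=m,\ n\in C^\infty(\bar A;\mathbb S^2)\big\}.\tag{2}$$
Every minimizer has the form $u=n1_A$, where:

* (a) $A$ is a bounded open set with finitely many components;
* (b) $\mathcal H^2(\partial A\,\triangle\, J_u)=0$, and $C^{-1}r^2\le\mathcal H^2(\partial A\cap B_r(x))\le Cr^2$ for $x\in\partial A$ and $0<r\le1$;
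* (c) $n$ is real analytic in all of $A$. In particular, it has no point defects in $A$.

Inner walls, if present, are part of $\partial A$.

Our main result solves the classical problem for small drops. Fix $e\in\mathbb S^2$ and let
$$K=\{x:x\cdot\nu<\bar g(e,\nu)\ \text{for all }\nu\in\mathbb S^2\},\qquad m_0=|K|,\qquad\varepsilon=(m/m_0)^{1/3}.$$
Let $G$ be the group of $O\in SO(3)$ such that $Oe=\chi_Oe$ with $\chi_O\in\{\pm1\}$.

**Theorem 2.** Assume (1) and $-\frac12<\lambda<1$. There is $m_1>0$ such that, for $0<m<m_1$, the minimizer of $\mathcal F$ in $X_m$ is unique up to translations and rotations. It has no inner walls. It equals $n1_A$, where $A$ is a uniformly convex $C^\infty$ domain and $n\in C^\infty(\bar A;\mathbb S^2)$. It is therefore also the unique solution of the classical problem.

After a rigid motion, $OA=A$ and $n(Ox)=\chi_OOn(x)$ for all $O\in G$. Moreover $A=\varepsilon\Psi(K)$ for a diffeomorphism $\Psi$, and
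$$\|\Psi-\mathrm{id}\|_{C^4}+\|n(\varepsilon\,\cdot)-e\|_{C^4}\le C\varepsilon.$$

The restriction on the volume cannot be removed.

**Theorem 3.** Let $K_{11}=K_{22}=K_{33}=K_{24}>0$, $q_0=0$ and $-1<\lambda<0$. For all large $m$, no minimizing set $A$ in Theorem 1 is convex.

For $\lambda\notin[-\frac12,1]$, I do not prove that the unrelaxed infimum is attained. By (2), it is attained exactly when some relaxed minimizer satisfies $S_g(u)=S_{\bar g}(u)$. Nor do I prove smoothness of $\partial A$ at arbitrary volume.

The proofs do not use the existence theorem of [GP]. Their common starting point is that removing material from a minimizer yields a uniform trace inequality on it (Lemma 6). This allows us to compare an arbitrary small minimizer directly with a smooth critical point, without any regularity theory for the free boundary.

## 2. Preliminaries

Surface integrals are taken with respect to $\mathcal H^2$, and inclusions of rectifiable sets hold up to $\mathcal H^2$-null sets. We write $P(E)$ for the perimeter, $\nu_E$ for the outer normal, and $E^0,E^1$ for the points of density $0$ and $1$. Surface densities are extended to be positively one-homogeneous in their second variable $p$.

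**Lemma 4.** There are constants with $0<a\le\bar g\le g\le a'$ on $\mathbb S^2\times\mathbb S^2$, and $\bar g(n,\cdot)$ is convex. If $\bar g(n,\nu)<g(n,\nu)$, there are linearly independent $p_1,p_2$ with
$$\nu=p_1+p_2,\qquad\bar g(n,\nu)=g(n,p_1)+g(n,p_2).$$

*Proof.* For orthonormal $\nu,\tau$,
$$\partial^2_{pp}g(n,\nu)[\tau,\tau]=1+\lambda\big(2(n\cdot\tau)^2-(n\cdot\nu)^2\big)\ge\min\{1-\lambda,1+2\lambda\}.\tag{3}$$
This settles the case $-\frac12\le\lambda\le1$. If $\lambda>1$, the middle expression is nonnegative where $\lambda(n\cdot\nu)^2\le1$. If $\lambda<-\frac12$, it is at least $-2-4\lambda>0$ where $|\lambda||n\times\nu|^2\le1+\lambda$.

Outside these regions, $\bar g(n,p)$ equals $2\sqrt\lambda\,|n\cdot p|$ or $2\sqrt{|\lambda|(1+\lambda)}\,|n\times p|$, respectively. Thus, away from the origin, $\bar g(n,\cdot)$ is positive, $C^1$, and piecewise $C^2$ with nonnegative Hessian. Hence it is convex.

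Suppose $\bar g(n,\nu)<g(n,\nu)$. In a plane containing $n$ and $\nu$, the vector $\nu$ lies inside a sector of angle less than $\pi$ on which $\bar g$ is linear and on whose edges $\bar g=g$. Decompose $\nu$ along these edges. ∎

**Normalization.** For $n=e_3$ and $M=\nabla n$, whose third row vanishes, four times the quadratic part of $W$ equals
$$\begin{aligned}&(2K_{11}-K_{24})(M_{11}+M_{22})^2+(2K_{22}-K_{24})(M_{21}-M_{12})^2\\&\quad+2K_{33}(M_{13}^2+M_{23}^2)+K_{24}\big[(M_{11}-M_{22})^2+(M_{12}+M_{21})^2\big].\end{aligned}$$
This is positive definite by (1). In the quadratic part, replace $M$ by $(\mathrm{Id}-n\otimes n)M$ and add $|M^Tn|^2$. This does not change its value on unit vector fields. We can therefore write
$$W/\gamma=Q(n,M)+L(n):M+\text{const},$$
where $Q$ and $L$ are polynomial in $n$, and $Q(n,\cdot)$ is a positive definite quadratic form on all matrices when $|n|=1$.

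Fix $b\ge1$ with $|L(n):M|^2\le bQ(n,M)$ for $|n|=1$, and put
$$W_\varepsilon(n,M)=\varepsilon^{-1}Q(n,M)+L(n):M+b\varepsilon.$$
Then
$$|L(n):M|\le\tfrac12\big(\varepsilon^{-1}Q(n,M)+b\varepsilon\big),\tag{4}$$
so $W_\varepsilon$ is comparable to $\varepsilon^{-1}|M|^2+\varepsilon$. Define
$$F(u;B)=\int_{\Omega_u\cap B}W_\varepsilon(u,\nabla u)+S_{\bar g}(u;B),\qquad F(u)=F(u;\mathbb R^3).$$
On $X_{m_0}$ we have $\bar{\mathcal F}(u(\cdot/\varepsilon))=\gamma\varepsilon^2F(u)+\text{const}$. In Sections 3–6, *minimizer* means a minimizer of $F$ in $X_{m_0}$. The functional $F$ is invariant under translations and under $u\mapsto\pm Ou(O^{-1}\cdot)$ for $O\in SO(3)$.

Let $\phi=\bar g(e,\cdot)$ and $\Phi(E)=\int_{\partial^*E}\phi(\nu_E)$. The Wulff inequality states that $\Phi(E)\ge3m_0^{1/3}|E|^{2/3}$, with equality exactly for translates of dilates of $K$. In particular,
$$I:=\inf_{X_{m_0}}F\le F(e1_K)=(3+b\varepsilon)m_0.\tag{5}$$

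**Compactness and semicontinuity.** We use the following facts from [AFP, Theorems 4.7, 4.8, 5.8, 5.22 and Example 5.23]. Suppose $u_k\in X$ are supported in a fixed ball and $\|\nabla u_k\|_2+\mathcal H^2(J_{u_k})$ is bounded. Then a subsequence converges in $L^1$ to some $u\in X$, with $\nabla u_k\rightharpoonup\nabla u$ in $L^2$. Along it the bulk energy is lower semicontinuous, and
$$S_\psi(u;U)\le\liminf S_\psi(u_k;U)\tag{6}$$
for every open $U$ and every positive continuous $\psi$ that is even and convex in $p$.

## 3. Existence and a trace inequality

Put $\Lambda=2(3+b\varepsilon)$ and $F_\Lambda(v)=F(v)+\Lambda(m_0-|\Omega_v|)_+$.

**Lemma 5.** Every $v\in X$ satisfies $F_\Lambda(v)\ge I$, with strict inequality if $|\Omega_v|\ne m_0$.

*Proof.* The case $v=0$ follows from (5). Otherwise write
$$f(t)=F(v(\cdot/t))=t\alpha_1+t^2\alpha_2+t^3\alpha_3+t^2S_{\bar g}(v),\qquad\alpha_1\ge0,\quad\alpha_3>0.$$
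By (4), $2t^2|\alpha_2|\le t\alpha_1+t^3\alpha_3$. Hence $0<tf'(t)\le4f(t)$.

Let $s=|\Omega_v|/m_0$, so that $f(s^{-1/3})\ge I$. If $s>1$, we get $F(v)>I$. If $s<1$, we get $F(v)\ge s^{4/3}I\ge I-\frac43I(1-s)$, and $\frac43I<\Lambda m_0$. ∎

Consequently every minimizer satisfies
$$F(u)\le F(v)+\Lambda|\Omega_u\setminus\Omega_v|\qquad\text{for all }v\in X.\tag{7}$$
Call $u\in X$ *inward minimizing* if (7) holds for all $v=u1_{E^c}$ with $E\subset\Omega_u$ of finite perimeter. This is an analogue of Bucur's shape subsolutions [Bu].

**Lemma 6.** Let $u$ be inward minimizing, and write $\Omega=\Omega_u$, $J=J_u$. The following hold with constants depending only on $a$, $a'$ and an upper bound for $\Lambda$.

* (i) $F(u;B_r(x))\le Cr^2$ for all $x$ and $r\le1$.
* (ii) $|\Omega\cap B_r(x)|\ge cr^3$ for $x\in\operatorname{spt}u$ and $r\le1$.
* (iii) If $f\in SBV\cap L^\infty(\mathbb R^3;\mathbb R^3)$ vanishes outside $\Omega$ and $J_f\subset J$, then
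$$\|f\|_3^2+\int_J\big(|f^+|^2+|f^-|^2\big)\le C\big(\|\nabla f\|_2^2+\|f\|_2^2\big).$$

*Proof.* Compare $u$ with $u1_{E^c}$. The surface density is unchanged on $E^0$. At a.e. point of $J\setminus E^0$, at least one unit trace is replaced by zero, which saves at least $a$. New jumps occur only on $\partial^*E\setminus J$, and cost at most $a'$. Therefore
$$\int_EW_\varepsilon+a\,\mathcal H^2(J\setminus E^0)\le a'\,\mathcal H^2(\partial^*E\setminus J)+\Lambda|E|.\tag{8}$$
In particular,
$$aP(E)\le(a+a')\,\mathcal H^2(\partial^*E\setminus J)+\Lambda|E|.\tag{9}$$

Take $E=\Omega\cap B_r(x)$. Then $\partial^*E\setminus J\subset\Omega^1\cap\partial B_r(x)$ and $J\cap B_r(x)\subset J\setminus E^0$. So (8) gives (i).

With $V(r)=|\Omega\cap B_r(x)|$, inequality (9) and the isoperimetric inequality give $V^{2/3}\le C(V'+V)$ a.e. For small $r$ the last term can be absorbed. If $x\in\operatorname{spt}u$, then $V>0$, and integration gives (ii).

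For (iii), put $h=|f|^2$, apply (8) to $E=\{h>t\}$, and integrate over $t>0$. A point of $J$ does not belong to $E^0$ when $t<\max\{h^+,h^-\}$. The coarea formula therefore gives
$$a\int_J\max\{h^+,h^-\}\le a'|Dh|(\mathbb R^3\setminus J)+\Lambda\int h=a'\int|\nabla h|+\Lambda\int h.$$
The right side is at most $C(\|\nabla f\|_2^2+\|f\|_2^2)$. The same bound follows for $|Dh|(\mathbb R^3)$, and then for $\|h\|_{3/2}$ by the Sobolev inequality. ∎

**Packing.** Let $u$ be inward minimizing with $|\Omega_u|\le m_0$. By (ii), its support is covered by a bounded number of open balls of radius $2$. The components of their union split the support into boundedly many compact pieces of bounded diameter. We can translate these pieces to disjoint positions in a fixed ball $B_{R_0}$, without changing energy or volume. The radius $R_0$ is independent of $u$, and is uniform for $\varepsilon\le1$.

**Existence.** By the direct method, $F_\Lambda$ has a minimizer $u_R$ among the $v\in X$ supported in $\bar B_R$ with $|\Omega_v|\le m_0$. It is inward minimizing. By packing, $F_\Lambda(u_R)=F_\Lambda(u_{R_0})$ for all $R\ge R_0$.

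If $v\in X_{m_0}$, then $\liminf_{R\to\infty}\mathcal H^2(\Omega_v^1\cap\partial B_R)=0$. Hence
$$F_\Lambda(u_{R_0})\le\liminf_{R\to\infty}F_\Lambda(v1_{B_R})\le F(v).$$
Thus $F_\Lambda(u_{R_0})\le I$. By Lemma 5, $u_{R_0}$ has volume $m_0$ and is a minimizer. By (7) and Lemma 6(ii), every minimizer has compact support.

## 4. Proof of Theorem 1(a)–(c)

Here $\varepsilon$ is fixed and constants may depend on it. Let $u$ be a minimizer and $J=J_u$. By Lemma 6(i),
$$\mathcal M(x,r):=\int_{B_r(x)}|\nabla u|^2+\mathcal H^2(J\cap B_r(x))\le C_0r^2\qquad(r\le1).\tag{10}$$
We adapt the decay argument of De Giorgi, Carriero and Leaci [DCL, CL] to our energy and to the presence of voids.

**Lemma 7.** There is $C_1$ such that for every $\tau\in(0,\frac14)$ there is $\theta=\theta(\tau)>0$ with the following property. If $r\le1$ and $\mathcal H^2(J\cap B_r(x))\le\theta r^2$, then
$$\mathcal M(x,\tau r)\le\max\{C_1\tau^3\mathcal M(x,r),\ r^3/\theta\}.$$

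*Proof.* Suppose the assertion fails for some $\tau$, along $x_k$, $r_k$ and $\theta_k\to0$. We pass to subsequences freely. On $B_1$ put $u_k(y)=u(x_k+r_ky)$, and let
$$j_k=\mathcal H^2(J_{u_k})\le\theta_k,\qquad\delta_k^2=\frac{\mathcal M(x_k,r_k)}{r_k}=\int_{B_1}|\nabla u_k|^2+r_kj_k,\qquad\kappa_k=\frac{r_k}{\delta_k^2}.$$
We have $r_k^2/\theta_k\le\delta_k^2\le C_0r_k$. So $r_k$, $\delta_k$ and $r_k/\delta_k$ tend to zero, and $\kappa_kj_k\le1$.

*Step 1: linearization.* Since $\mathcal M(x_k,\tau r_k)>0$, the ball $B_{\tau r_k}(x_k)$ meets $\operatorname{spt}u$. Lemma 6(ii) gives $|\{u_k\ne0\}|\ge c$. The relative isoperimetric inequality then gives $|\{u_k=0\}|\le Cj_k^{3/2}$ for large $k$.

The Poincaré inequality in $SBV$ [AFP, Theorem 4.14 and Remark 4.15] provides componentwise truncations $\bar u_k$ of $u_k$ and constants $c_k$ with
$$\|\bar u_k-c_k\|_6\le C\delta_k,\qquad|\{\bar u_k\ne u_k\}|\le Cj_k^{3/2}.$$
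Since $|\bar u_k|=1$ on at least half of $B_1$, we have $\big||c_k|-1\big|\le C\delta_k$. We may thus take $|c_k|=1$ and, after rotating the configuration, $c_k=e$.

Let $\Pi$ be the nearest-point projection onto the disc $\mathbb D=\{z\in e^\perp:|z|\le\frac12\}$. Put
$$N(z)=z+\sqrt{1-|z|^2}\,e,\qquad v_k=\Pi(\bar u_k)/\delta_k.$$
Then $\|v_k\|_6\le C$, $|\nabla v_k|\le|\nabla u_k|/\delta_k$ and $J_{v_k}\subset J_{u_k}$. Also $N(\Pi n)=n$ for unit vectors $n$ with $|n-e|\le\frac12$. Hence the set $Z_k=\{N(\delta_kv_k)\ne u_k\}$ satisfies
$$|Z_k|\le C(j_k^{3/2}+\delta_k^6),\qquad(1+\kappa_k)|Z_k|\to0.\tag{11}$$

By $SBV$ compactness applied to truncations, $v_k\to v$ in $L^2$ and $\nabla v_k\rightharpoonup\nabla v$ in $L^2$. Since $j_k\to0$, the limit belongs to $H^1(B_1;e^\perp)$, and $\|\nabla v\|_2\le1$. Outside $Z_k$ we have $\nabla u_k/\delta_k=DN(\delta_kv_k)\nabla v_k$ a.e. It follows that $\nabla u_k/\delta_k\rightharpoonup\nabla v$.

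Consider the positive measures $\mu_k(B)=F(u;x_k+r_kB)/(r_k\delta_k^2)$ on $B_1$. Explicitly,
$$\mu_k(B)=\frac1{\delta_k^2}\int_{B\cap\{u_k\ne0\}}\big[\varepsilon^{-1}Q(u_k,\nabla u_k)+r_kL(u_k):\nabla u_k+b\varepsilon r_k^2\big]+\kappa_kS_{\bar g}(u_k;B).$$
Their masses are bounded, so $\mu_k\overset*\rightharpoonup\mu$. The terms containing $L$ and $b$ tend to zero. By semicontinuity,
$$\mu\ge q(\nabla v)\,dy,\qquad\text{where }q(M)=\varepsilon^{-1}Q(e,M).\tag{12}$$

*Step 2: comparison.* Fix $\rho\in(\frac12,1)$ with $\mu(\partial B_\rho)=0$. Take $\rho'\in(\rho,1)$, a cutoff $\zeta\in C_c^\infty(B_{\rho'};[0,1])$ equal to $1$ on $B_\rho$, and $w\in C^\infty(\bar B_1;e^\perp)$. Replace $u_k$ in a ball $B_{\rho_k}$ by
$$N\big(\delta_k(\zeta w+(1-\zeta)v_k)\big),\qquad\text{where }\operatorname{spt}\zeta\subset B_{\rho_k}\subset B_{\rho'}.$$
For large $k$ the argument of $N$ lies in $\mathbb D$. By Fubini's theorem, $\rho_k$ can be chosen so that the jump created on $\partial B_{\rho_k}$ has area at most $C_\zeta|Z_k|$. Its normalized cost tends to zero by (11). All other jumps in $B_{\rho_k}$ lie in $J_{u_k}\setminus B_\rho$. The normalized volume term in (7) is $O(r_k^2/\delta_k^2)$. Passing to the limit in (7), we obtain
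$$\mu(B_\rho)\le\int_{B_\rho}q(\nabla w)+C\mu(\bar B_{\rho'}\setminus B_\rho)+C\int_{B_{\rho'}\setminus B_\rho}\big(|\nabla w|^2+|\nabla\zeta|^2|w-v|^2\big).$$

By density this holds for all $w\in H^1(B_1;e^\perp)$. Taking $w=v$ outside $B_\rho$ and letting $\rho'\downarrow\rho$ gives $\mu(B_\rho)\le\int_{B_\rho}q(\nabla w)$. Together with (12), this shows that $\mu=q(\nabla v)\,dy$ in $B_\rho$, and that $v$ minimizes $\int q(\nabla v)$ there with its own boundary values.

Thus $v$ solves a constant-coefficient elliptic system, and $|\nabla v|\le C$ in $B_{1/4}$. Therefore
$$\limsup_k\frac{\mathcal M(x_k,\tau r_k)}{\mathcal M(x_k,r_k)}\le C\mu(\bar B_\tau)\le C'\tau^3,$$
with $C'$ independent of $\tau$ and $C_1$. This is a contradiction if $C_1>C'$. ∎

**The jump set is essentially closed.** Fix $\tau\in(0,\frac14)$ with $C_1\tau^{1/2}\le1$, and let $\theta=\theta(\tau)$. Then fix $\tau'\in(0,\frac14)$ with $C_0C_1\tau'\le\theta$, and let $\theta'=\theta(\tau')$. Suppose
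$$r\le\min\{1,\ \theta\theta'\tau'^2,\ \theta^2\tau^{5/2}\},\qquad\mathcal H^2(J\cap B_r(y))\le\theta'r^2.$$
With $s=\tau'r$, Lemma 7 and (10) give $\mathcal M(y,s)\le\theta s^2$. By induction, Lemma 7 then gives
$$\mathcal M(y,\tau^is)\le\theta s^2\tau^{5i/2}\qquad(i\ge0).$$
So $J$ has two-dimensional density zero at $y$.

If $\mathcal H^2(J\cap B_{2r}(x))\le\theta'r^2$, this applies to every $y\in B_r(x)$. Since $J$ has density one at a.e. of its points, it follows that $\mathcal H^2(J\cap B_r(x))=0$.

Let $\Sigma$ be the support of the restriction of $\mathcal H^2$ to $J$. We have shown that $\mathcal H^2(J\cap B_r(x))\ge cr^2$ for $x\in\Sigma$ and $r\le1$. As $J$ has density zero $\mathcal H^2$-a.e. outside $J$, we conclude that $\mathcal H^2(\Sigma\triangle J)=0$.

**The open drop.** Outside $\Sigma$ we have $u\in H^1_{\rm loc}$. By (10) and Morrey's Dirichlet growth theorem, $u$ is locally $C^{0,1/2}$ there. Hence $|u|$ is locally constant outside $\Sigma$, and
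$$A=\{x\notin\Sigma:|u(x)|=1\}$$
is open and bounded, with $\partial A\subset\Sigma$. Since $u=0$ a.e. outside $\bar A$, also $\Sigma\subset\bar A\setminus A$. Thus $\partial A=\Sigma$, which proves (b).

A component $E$ of $A$ has $\partial E\subset\Sigma$. It therefore has finite perimeter, and (9) gives $aP(E)\le\Lambda|E|$. By the isoperimetric inequality, $|E|\ge c$. This proves (a).

Finally, $n=u|_A$ is Hölder continuous and locally minimizes the bulk energy. In a chart of $\mathbb S^2$, the integrand is analytic and is a quadratic polynomial in the gradient with positive definite leading part. Continuous weak solutions of the corresponding Euler–Lagrange system are smooth [Gi, Chapter VI] and hence analytic [Mo]. This proves (c).

The mechanism behind (c) is that a point defect costs order $r$ in $B_r$, whereas a cavity costs order $r^2$. For the hedgehog this was observed by Bedford [Be, §8].

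## 5. Proof of the identity (2)

Since $\bar g\le g$, it suffices to approximate a minimizer $u=n1_A$ by smooth drops whose unrelaxed energies have upper limit at most the relaxed energy of $u$. The volumes need only converge, because a dilation with ratio tending to one corrects them.

**Step 1: moving away from $\Sigma$.** This step follows ideas from [GP]. The set $\Sigma$ is compact and rectifiable and satisfies a lower density bound. By [AFP, Theorem 2.104],
$$s^{-1}|\{\operatorname{dist}(\cdot,\Sigma)<s\}|\to2\mathcal H^2(\Sigma)\qquad(s\to0).$$
Let $A_t=\{x\in A:\operatorname{dist}(x,\Sigma)>t\}$ and $A^t=\{\operatorname{dist}(\cdot,A)<t\}$. By the coarea formula, the left side equals $s^{-1}\int_0^s(P(A_t)+P(A^t))\,dt$. Also $\liminf_{t\to0}P(A^t)\ge P(A)$. Hence there are $t_k\to0$ such that $u_k=n1_{A_{t_k}}$ satisfies
$$\limsup S_1(u_k)\le2\mathcal H^2(\Sigma)-P(A)=S_1(u).$$

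Let $\psi$ be smooth and even in $\nu$. For small $t>0$, the homogeneous extensions of $1\pm t\psi$ are convex in $p$. Applying (6) to both gives $S_\psi(u_k)\to S_\psi(u)$. By uniform approximation the same holds for $\psi=\bar g$. Thus $F(u_k)\to F(u)$.

**Step 2: corrugation.** We may now work with a set $E\Subset A$ of finite perimeter and the fixed smooth field $n$. Such a set can be approximated in $L^1$, with convergence of perimeters, by polyhedra and also by smooth sets, within a fixed compact subset of $A$ [Ma, Chapter 13]. Along these approximations, the boundary integrals of $g(n(x),\nu)$ and $\bar g(n(x),\nu)$ converge, by Reshetnyak's continuity theorem [AFP, Theorem 2.39].

So it suffices, given a polyhedron $E\Subset A$ and $\eta>0$, to find a polyhedron $E'\Subset A$ with
$$|E\triangle E'|<\eta,\qquad\int_{\partial^*E'}g(n,\nu)\le\int_{\partial^*E}\bar g(n,\nu)+\eta.$$

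Cover the faces, up to a small area, by finitely many small disjoint closed discs in their relative interiors. On a disc with centre $x_0$ and normal $\nu$, freeze the director at $n_0=n(x_0)$. If $\bar g(n_0,\nu)=g(n_0,\nu)$, do nothing. Otherwise take $p_1,p_2$ from Lemma 4. Glue thin triangular prisms side by side on the disc, so that their two free long faces have outer area vectors $p_1,p_2$ per unit area of the base.

As the width of the prisms tends to zero, so do their height, the area of their ends, and the uncovered area of the disc. The frozen energy per unit area of the disc tends to $g(n_0,p_1)+g(n_0,p_2)=\bar g(n_0,\nu)$. The total area stays bounded because $|p_1|+|p_2|\le a'/a$. Hence the error from freezing $n$ tends to zero with the radii of the discs. This completes the proof of Theorem 1. ∎

## 6. Proof of Theorem 2

Now $-\frac12<\lambda<1$, so $\bar g=g$. **All constants in this section are independent of small $\varepsilon$.**

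By (3), $\phi-c|\cdot|$ is convex for some $c>0$. Thus $K$ is smooth and uniformly convex. It equals $\{\phi^\circ<1\}$, where $\phi^\circ$ is the dual norm, and $\nabla\phi(\nu_K(x))=x$ on $\partial K$. It is a critical point of $\Phi(E)-2|E|$, with critical value $m_0$.

### 6.1. Stability of the shape

Let $d=\operatorname{dist}(\cdot,\partial K)$. Let $\xi$ be a smooth compactly supported extension of $\nu_K$, of unit length near $\partial K$. Define
$$\mathcal D(E)=\int_{\partial^*E}\big(|\nu_E-\xi|^2+d^2\big)+\int_{E\triangle K}d\,dx.$$
Fix a large $R$. We consider sets $E\subset B_R$ with $P(E)\le R$ and $|E|\ge m_0/2$, and constants may depend on $R$. Since $|\{d<t\}\cap B_R|\le Ct$,
$$|E\triangle K|^2\le C\mathcal D(E).\tag{13}$$

**Lemma 8.** For such sets the following hold.

(a) We have
$$c\,\mathcal D(E)\le\Phi(E)-2|E|-m_0+C(|E|-m_0)^2+C\Big|\int_Ex\,dx\Big|^2.$$

(b) Let $\mathcal R(E)=\int_{\partial^*E}\varrho(x,\nu_E)+\int_Ef$, where
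$$\|\varrho\|_{C^3(\bar B_R\times\mathbb S^2)}+\|f\|_{C^1(\bar B_R)}\le\eta.$$
If the first variation of $\mathcal R$ vanishes at $K$, then $|\mathcal R(E)-\mathcal R(K)|\le C\eta\,\mathcal D(E)$.

*Proof.* (a) Put $s=(|E|/m_0)^{1/3}$ and
$$\delta=\Phi(E)-3m_0s^2=\Phi(E)-2|E|-m_0+m_0(s-1)^2(2s+1)\ge0.$$
It suffices to prove $\mathcal D(E)\le C\big(\delta+(s-1)^2+|\int_Ex|^2\big)$. As $\mathcal D(E)\le C$, we may assume that $\delta$ is small.

Let $\pi(x)=x/\phi^\circ(x)$. Neumayer's quantitative Wulff inequality for uniformly elliptic $C^2$ surface tensions [Ne, Theorem 1.3] states that we can write $E=y+sE'$ with
$$\omega:=\int_{\partial^*E'}\big(\phi(\nu)-\nu\cdot\pi\big)\le C\big(\Phi(E')-\Phi(K)\big)\le C\delta.$$
Since $\operatorname{div}\pi=2/\phi^\circ$ and $|E'|=|K|$,
$$\omega=\Phi(E')-\Phi(K)+2\int_{E'\triangle K}|1-1/\phi^\circ|.\tag{14}$$
For small $\delta$ this forces $|E'\cap K|>0$. So $y$ is bounded and $E'$ lies in a fixed ball. As $d$ is comparable to $|\phi^\circ-1|$, we obtain $\int_{E'\triangle K}d\le C\delta$.

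The field $(\phi^\circ-1)^2\pi$ vanishes on $\partial K$ and has divergence $2(1-1/\phi^\circ)(2\phi^\circ-1)$. The divergence theorem and (14) give
$$\int_{\partial^*E'}(\phi^\circ-1)^2\phi(\nu)\le C\omega+\int(1_{E'}-1_K)\operatorname{div}\big[(\phi^\circ-1)^2\pi\big]\le C\delta.$$
Convexity of $\phi-c|\cdot|$ gives $\phi(\nu)-\nu\cdot\pi\ge\frac c2|\nu-\nu_K(\pi)|^2$. Also $|\xi-\nu_K(\pi)|\le Cd$. Altogether, $\mathcal D(E')\le C\delta$.

Now $\int_Ex=|E|y+s^4\int_{E'}x$ and $\int_Kx=0$. So (13) gives $|y|\le C(|\int_Ex|+\sqrt\delta)$. Put $t=|y|+|s-1|$. The functions $\xi$ and $d$ are Lipschitz, and $(y+sK)\triangle K\subset\{d\le Ct\}$. Hence
$$\mathcal D(E)\le C\big(\mathcal D(E')+t|E'\triangle K|+t^2\big)\le C(\delta+t^2).$$
This proves (a).

(b) Put $Y(x)=\zeta(x)\partial_p\varrho(x,\xi(x))$, where $\zeta$ is a cutoff equal to $1$ near $\partial K$ and supported where $|\xi|=1$. Homogeneity and Taylor's formula give
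$$|\varrho(x,\nu)-Y(x)\cdot\nu|\le C\eta\big(|\nu-\xi(x)|^2+d(x)^2\big)\qquad\text{on }B_R\times\mathbb S^2.$$
By the divergence theorem,
$$\Big|\mathcal R(E)-\mathcal R(K)-\int(1_E-1_K)(\operatorname{div}Y+f)\Big|\le C\eta\,\mathcal D(E).$$
Along smooth variations of $K$ the right side is of second order. Criticality therefore means that $\operatorname{div}Y+f=0$ on $\partial K$. Thus $|\operatorname{div}Y+f|\le C\eta d$, and (b) follows. ∎

### 6.2. A smooth critical drop

For a smooth director $n$, put
$$\sigma=\partial_MW_\varepsilon(n,\nabla n),\qquad\alpha=\partial_nW_\varepsilon(n,\nabla n)-\operatorname{div}\sigma,\qquad\beta(x,\nu)=\sigma(x)\nu+\partial_ng(n(x),\nu).$$
A superscript $\top$ denotes the component orthogonal to $n$. The equilibrium equations of a smooth drop $(A,n)$ are
$$\alpha^\top=0\ \text{ in }A,\qquad\beta^\top(x,\nu_A)=0\ \text{ on }\partial A,\tag{15}$$
$$W_\varepsilon(n,\nabla n)+\operatorname{div}\big[\partial_pg(n,\nu_A)\big]=\mu\ \text{ on }\partial A,\qquad|A|=m_0.\tag{16}$$
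Here $\mu\in\mathbb R$, and $\nu_A$ is extended as the gradient of the signed distance. If $n$ is extended beyond $\bar A$ and held fixed, the first equation in (16) says that $A$ is critical for
$$\mathcal G(E)=\int_{\partial^*E}g(n,\nu_E)+\int_E\big(W_\varepsilon(n,\nabla n)-\mu\big).\tag{17}$$

**Lemma 9.** For small $\varepsilon$, (15)–(16) has a $C^\infty$ solution $(A_*,n_*,\mu)$ with the $G$-symmetry stated in Theorem 2. We have $A_*=\Psi(K)$ for a diffeomorphism $\Psi$ of $\mathbb R^3$, and $n_*$ extends to a unit field on $\mathbb R^3$, with
$$\|\Psi-\mathrm{id}\|_{C^4}+\|n_*-e\|_{C^4}+|\mu-2|\le C\varepsilon.\tag{18}$$
In particular, $A_*$ is uniformly convex.

*Proof.* The unknowns are $\mu\in\mathbb R$, $h\in C^{4,1/2}(\partial K)$ and $z\in C^{4,1/2}(\bar K;e^\perp)$, subject to
$$h(Ox)=h(x),\qquad z(Ox)=\chi_OOz(x)\qquad(O\in G).$$
Let $\Psi_h(x)=x+\zeta(x)h(\hat x)\nu_K(\hat x)$. Here $\hat x$ is the nearest point of $\partial K$, and $\zeta$ is a cutoff depending only on $d$, supported in a tubular neighbourhood and equal to $1$ near $\partial K$. With the chart $N$ of Section 4, set
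$$A=K_h:=\Psi_h(K),\qquad n=N(\varepsilon z)\circ\Psi_h^{-1}.$$

Multiply (15) by $DN(\varepsilon z)^T$ and pull all equations back to $K$. Their residuals define a map into
$$C^{2,1/2}(\bar K;e^\perp)\times C^{3,1/2}(\partial K;e^\perp)\times C^{2,1/2}(\partial K)\times\mathbb R.$$
By invariance of the energy, it takes values in the subspace with the same symmetries.

In the pulled-back variables, $\nabla n=\varepsilon H$ with $H=DN(\varepsilon z)\nabla z(\nabla\Psi_h)^{-1}$. Therefore $\sigma=\partial_MQ(n,H)+L(n)$, while $W_\varepsilon$ and $\partial_nW_\varepsilon$ are $\varepsilon$ times polynomials in $(n,H)$. The map thus extends smoothly through $\varepsilon=0$.

At $\varepsilon=0$, equations (16) do not involve $z$, and are solved by $h=0$, $\mu=2$. Equations (15) then become an inhomogeneous linear Neumann problem for the form $\int_KQ(e,\nabla z)$, which is coercive modulo constants. By Lax–Milgram and Schauder theory [ADN], such a problem is solvable exactly when the resultant of its interior and boundary data vanishes, and the solution is unique up to a constant.

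No nonzero vector of $e^\perp$ is invariant under all rotations about $e$. So symmetric data have zero resultant, and there is no nonzero symmetric constant. The Neumann operator is therefore an isomorphism between the symmetric spaces. In particular we obtain a solution $z_0$.

The derivative of the full system in $(z,h,\mu)$ at this solution is block triangular. One diagonal block is the Neumann operator. The other is
$$(h,\dot\mu)\mapsto\Big(\mathcal Lh-\dot\mu,\ \int_{\partial K}h\Big),$$
where $\mathcal L$ is the self-adjoint elliptic operator representing the second variation of $\Phi-2|\cdot|$ at $K$.

Suppose a symmetric pair lies in its kernel. Then $\int h=\int h\mathcal Lh=0$, so
$$\Phi(K_{th})-2|K_{th}|-m_0=o(t^2),\qquad|K_{th}|-m_0=O(t^2).$$
By symmetry $K_{th}$ has barycentre zero. Lemma 8(a) gives $\mathcal D(K_{th})=o(t^2)$. But $\mathcal D(K_{th})\ge ct^2\int h^2$ for small $t$, so $h=0$ and $\dot\mu=0$. By the Fredholm alternative in the symmetric spaces, this block is also an isomorphism.

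The implicit function theorem now gives a solution with $\|h\|+\|z-z_0\|+|\mu-2|\le C\varepsilon$. Put $\Psi=\Psi_h$. Extend $z\circ\Psi^{-1}$ to a function $\tilde z$ bounded in $C^4(\mathbb R^3;e^\perp)$, and put $n_*=N(\varepsilon\tilde z)$. This gives (18).

Smoothness follows by bootstrapping. Suppose $\partial A_*$ and $n_*|_{\bar A_*}$ are $C^{k,1/2}$. Then (16) is an elliptic equation for local graphs of $\partial A_*$, with coefficients and data in $C^{k-1,1/2}$. So $\partial A_*$ is $C^{k+1,1/2}$. Schauder estimates for (15) then give $n_*\in C^{k+1,1/2}(\bar A_*)$. ∎

### 6.3. A uniform Poincaré inequality on minimizers

Call a minimizer *normalized* if it is supported in $\bar B_{2R_0}$, the barycentre of $\Omega_u$ is zero, and $\int u\in[0,\infty)e$. Packing followed by a rigid motion turns any minimizer into a normalized one.

**Lemma 10.** Any sequence of normalized minimizers with $\varepsilon\to0$ converges to $e1_K$ in $L^1$. For small $\varepsilon$, every normalized minimizer $u$ and every $f$ as in Lemma 6(iii) satisfy
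$$\|f\|_2^2+\int_{J_u}\big(|f^+|^2+|f^-|^2\big)\le C\Big(\|\nabla f\|_2^2+\Big|\int f\Big|^2\Big).\tag{19}$$

*Proof.* Let $u_k$ be normalized minimizers with $\varepsilon_k\to0$. By (4) and (5),
$$\|\nabla u_k\|_2^2\le C\varepsilon_k,\qquad\limsup S_g(u_k)\le3m_0.$$
A subsequence converges to some $u_0\in X_{m_0}$ with $\nabla u_0=0$. By [AFP, Theorem 4.23], $u_0$ is piecewise constant on a Caccioppoli partition. Write $u_0=\sum_in_i1_{E_i}$ with distinct unit vectors $n_i$. By (6) and the Wulff inequality,
$$3m_0\ge S_g(u_0)=\sum_i\int_{\partial^*E_i}g(n_i,\nu)\ge3m_0^{1/3}\sum_i|E_i|^{2/3}.$$
Since $\sum|E_i|=m_0$, there is just one piece, and it is a Wulff shape. The normalization gives $u_0=e1_K$. Applying (6) on $\mathbb R^3\setminus\bar U$, we also find
$$\mathcal H^2(J_{u_k}\cap U)\to0\qquad\text{for every open }U\Subset K.\tag{20}$$

By Lemma 6(iii), to prove (19) it suffices to bound $\|f\|_2^2$. If this bound fails, there are such $u_k$ and corresponding $f_k$ with
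$$\|f_k\|_2=1,\qquad\|\nabla f_k\|_2+\Big|\int f_k\Big|\to0.$$
Lemma 6(iii) and $\mathcal H^2(J_{u_k})\le C$ show that $f_k$ is bounded in $L^3$ and in $BV$. So a subsequence converges in $L^2$ to a function $f$ that vanishes outside $K$, with $\|f\|_2=1$ and $\int f=0$. For $U\Subset K$, Lemma 6(iii) and (20) give
$$|Df_k|(U)\le C\|\nabla f_k\|_2+C\,\mathcal H^2(J_{u_k}\cap U)^{1/2}\to0.$$
Thus $f$ is constant on $K$, a contradiction. ∎

### 6.4. Every normalized minimizer is the critical drop

Let $u$ be a normalized minimizer and $u_*=n_*1_{A_*}$. Write
$$\Omega=\Omega_u,\qquad\Gamma=\Gamma_u,\qquad E=\Psi^{-1}(\Omega),\qquad\mathcal D=\mathcal D(E).$$
Lemma 8 applies to $E$ with a fixed $R$. From now on $\sigma,\alpha,\beta,\mathcal G$ and $\top$ refer to the extended field $n_*$.

**Step 1: changing the shape.** A change of variables in (17) gives $\mathcal G(\Psi(E))=\Phi(E)-2|E|+\mathcal R(E)$, where $\mathcal R$ has densities
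$$\varrho(x,p)=g\big(n_*(\Psi(x)),\operatorname{cof}\nabla\Psi(x)\,p\big)-\phi(p),$$
$$f=\big(W_\varepsilon(n_*,\nabla n_*)\circ\Psi-\mu\big)\det\nabla\Psi+2.$$
The set $K$ is critical for both $\mathcal G\circ\Psi$ and $\Phi-2|\cdot|$, hence for $\mathcal R$. By (18), Lemma 8(b) applies with $\eta=C\varepsilon$.

The sets $\Omega$, $A_*$ and $K$ all have volume $m_0$ and barycentre zero. Therefore
$$|E|-m_0=\int(1_E-1_K)(1-\det\nabla\Psi),\qquad\int_Ex=\int(1_E-1_K)(x-\Psi\det\nabla\Psi).$$
By (13) and (18), both quantities are $O(\varepsilon\sqrt{\mathcal D})$. For small $\varepsilon$, Lemma 8 yields
$$F(n_*1_\Omega)-F(u_*)=\mathcal G(\Omega)-\mathcal G(A_*)\ge c\,\mathcal D.\tag{21}$$

**Step 2: changing the director.** Put
$$w=u-n_*1_\Omega,\qquad T^2=\|w\|_2^2+\int_{J_u}\big(|w^+|^2+|w^-|^2\big).$$
The function $w$ is admissible in (19). Since $u$ and $n_*$ are unit fields,
$$w\cdot n_*=-\tfrac12|w|^2,\tag{22}$$
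and the same holds for the traces of $w$.

On $\Omega$ we have the exact expansion
$$W_\varepsilon(u,\nabla u)=W_\varepsilon(u,\nabla n_*)+\partial_MW_\varepsilon(u,\nabla n_*):\nabla w+\varepsilon^{-1}Q(u,\nabla w).$$
Because $|\nabla n_*|\le C\varepsilon$, the functions $W_\varepsilon(\cdot,\nabla n_*)$ and $\partial_MW_\varepsilon(\cdot,\nabla n_*)$ are uniformly bounded in $C^2$ on the unit ball. Hence
$$\begin{aligned}W_\varepsilon(u,\nabla u)-W_\varepsilon(n_*,\nabla n_*)\ge{}&\partial_nW_\varepsilon(n_*,\nabla n_*)\cdot w+\sigma:\nabla w\\&+c\varepsilon^{-1}|\nabla w|^2-C|w||\nabla w|-C|w|^2.\end{aligned}$$
On $\partial^*\Omega$, the inner traces satisfy
$$g(u,\nu)-g(n_*,\nu)\ge\partial_ng(n_*,\nu)\cdot w-C|w|^2.$$
The walls contribute at least $2a\mathcal H^2(\Gamma)$ to $F(u)$, and nothing to $F(n_*1_\Omega)$.

The field $\sigma^Tw$ is in $SBV$ and has compact support, so its distributional divergence has total integral zero. That is,
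$$\int_\Omega\big(\sigma:\nabla w+\operatorname{div}\sigma\cdot w\big)=\int_{\partial^*\Omega}w\cdot\sigma\nu_\Omega-\int_\Gamma(w^+-w^-)\cdot\sigma\nu.$$
Since $\sigma$ is uniformly bounded, these facts combine to give
$$\begin{aligned}F(u)-F(n_*1_\Omega)\ge{}&\frac c\varepsilon\|\nabla w\|_2^2+2a\mathcal H^2(\Gamma)+\int_\Omega\alpha\cdot w+\int_{\partial^*\Omega}\beta(x,\nu_\Omega)\cdot w\\&-CT\big(T+\|\nabla w\|_2+\mathcal H^2(\Gamma)^{1/2}\big).\end{aligned}\tag{23}$$

**Step 3: the linear terms.** By (18), $\alpha$ and $\beta$ are uniformly bounded and uniformly Lipschitz. By (15), $\alpha^\top\circ\Psi$ vanishes on $K$, so it is bounded by $Cd$ outside $K$. Likewise, the function
$$(x,\nu)\mapsto\beta^\top\Big(\Psi(x),\frac{\operatorname{cof}\nabla\Psi(x)\,\nu}{|\operatorname{cof}\nabla\Psi(x)\,\nu|}\Big)$$
is uniformly Lipschitz and vanishes at $(x,\nu_K(x))$ for $x\in\partial K$. It is therefore bounded by $C(d(x)+|\nu-\xi(x)|)$. Changing variables, we get
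$$\int_\Omega|\alpha^\top|^2+\int_{\partial^*\Omega}|\beta^\top(x,\nu_\Omega)|^2\le C\mathcal D.$$
The components of $\alpha$ and $\beta$ along $n_*$ contribute only quadratically in $w$, by (22). So the two linear terms in (23) are bounded in absolute value by $CT(\sqrt{\mathcal D}+T)$.

Add (21) and (23), and use $F(u)\le F(u_*)$. Young's inequality gives
$$\mathcal D+\mathcal H^2(\Gamma)+\varepsilon^{-1}\|\nabla w\|_2^2\le CT^2.\tag{24}$$

**Step 4: absorption.** Let a prime denote projection onto $e^\perp$. We have $\int u'=0$ by normalization, and $\int_{A_*}n_*'=0$ by symmetry. Thus, by (13) and (18),
$$\Big|\int w'\Big|=\Big|\int(1_\Omega-1_{A_*})n_*'\Big|\le C\varepsilon\sqrt{\mathcal D}.$$
By (22), $w\cdot e=w\cdot(e-n_*)-\frac12|w|^2$. Hence
$$\Big|\int w\cdot e\Big|\le C(\varepsilon+\|w\|_2)\,T.$$
By Lemma 10, $\|w\|_2\to0$ as $\varepsilon\to0$, uniformly over normalized minimizers. So for small $\varepsilon$, (19) and then (24) give
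$$T^2\le C\big(\|\nabla w\|_2^2+\varepsilon^2\mathcal D\big)\le C\varepsilon T^2.$$
Therefore $T=0$, and (24) gives $\mathcal D=0$. This means that $\Omega=A_*$ and $u=u_*$.

Finally, take any minimizer. After packing and a rigid motion it equals $u_*$. The support of $u_*$ is connected, so the packing involved only one piece. The original minimizer is therefore a rigid copy of $u_*$. Undoing the scaling proves Theorem 2. ∎

## 7. Proof of Theorem 3

Here $W=\frac12K_{11}|\nabla n|^2$. Suppose there are convex minimizers of volume $|B_1|R_k^3$ with $R_k\to\infty$. Rescale them to $(A_k,n_k)$ with $|A_k|=|B_1|$. Comparison with $(B_1,x/|x|)$ gives
$$\int_{A_k}|\nabla n_k|^2+\frac{2\gamma R_k}{K_{11}}\Big(\int_{\partial A_k}\bar g(n_k,\nu)-4\pi(1+\lambda)\Big)\le8\pi.$$
For $-1<\lambda<0$ we have $\bar g\ge1+\lambda+c|n\times\nu|^2$. Also $P(A_k)\ge4\pi$. Consequently
$$\int_{A_k}|\nabla n_k|^2\le8\pi,\qquad P(A_k)\to4\pi,\qquad\int_{\partial A_k}|n_k\times\nu|^2\to0.$$

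After translation, the convex sets $A_k$ converge to $B_1$ in Hausdorff distance. By convexity, their radial functions $\rho_k$ converge to $1$ in $W^{1,\infty}(\mathbb S^2)$. The maps $\tilde n_k(x)=n_k(\rho_k(x/|x|)x)$ therefore satisfy $\limsup\int_{B_1}|\nabla\tilde n_k|^2\le8\pi$.

A subsequence converges weakly in $H^1$ to a map $n$ whose trace satisfies $n\times x=0$ on $\partial B_1$. The function $n\cdot x\in H^{1/2}(\mathbb S^2;\{\pm1\})$ is constant, so we may assume that the trace is $x$.

By Brezis, Coron and Lieb [BCL], $x/|x|$ is the unique minimizer of the Dirichlet integral in $H^1(B_1;\mathbb S^2)$ with this trace, and its energy is $8\pi$. Hence $n=x/|x|$ and the convergence is strong in $H^1(B_1)$. Along a further subsequence it is strong in $H^1(\partial B_r)$ for some $r\in(0,1)$. The integral formula for the degree then shows that $\tilde n_k|_{\partial B_r}$ has degree one for large $k$.

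But $\tilde n_k$ is continuous in $B_1$ by Theorem 1(c), so this degree is zero. This contradiction proves the theorem. ∎

## References

[ADN] S. Agmon, A. Douglis, L. Nirenberg, Estimates near the boundary for solutions of elliptic partial differential equations satisfying general boundary conditions II, *Comm. Pure Appl. Math.* 17 (1964).

[AFP] L. Ambrosio, N. Fusco, D. Pallara, *Functions of Bounded Variation and Free Discontinuity Problems*, Oxford, 2000.

[Be] S. J. Bedford, Function spaces for liquid crystals, *Arch. Ration. Mech. Anal.* 219 (2016); arXiv:1411.5297.

[BCL] H. Brezis, J.-M. Coron, E. H. Lieb, Harmonic maps with defects, *Comm. Math. Phys.* 107 (1986).

[Bu] D. Bucur, Minimization of the $k$-th eigenvalue of the Dirichlet Laplacian, *Arch. Ration. Mech. Anal.* 206 (2012).

[CL] M. Carriero, A. Leaci, $S^k$-valued maps minimizing the $L^p$ norm of the gradient with free discontinuities, *Ann. Scuola Norm. Sup. Pisa* 18 (1991).

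[DCL] E. De Giorgi, M. Carriero, A. Leaci, Existence theorem for a minimum problem with free discontinuity set, *Arch. Ration. Mech. Anal.* 108 (1989).

[GL] Z. Geng, F. Lin, Two dimensional liquid crystal droplet problem with tangential boundary condition, arXiv:2106.10668.

[GP] A. Giacomini, S. Paparini, A shape optimization problem for nematic and cholesteric liquid crystal drops, *ESAIM Control Optim. Calc. Var.* 31 (2025), article 47; arXiv:2408.05651.

[Gi] M. Giaquinta, *Multiple Integrals in the Calculus of Variations and Nonlinear Elliptic Systems*, Princeton, 1983.

[HKL] R. Hardt, D. Kinderlehrer, F.-H. Lin, Existence and partial regularity of static liquid crystal configurations, *Comm. Math. Phys.* 105 (1986).

[LW] Q. Li, C. Wang, On a variational problem of nematic liquid crystal droplets, arXiv:2211.01218.

[LP] F.-H. Lin, C.-C. Poon, On nematic liquid crystal droplets, in *Elliptic and Parabolic Methods in Geometry*, A K Peters, 1996.

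[Ma] F. Maggi, *Sets of Finite Perimeter and Geometric Variational Problems*, Cambridge, 2012.

[Mo] C. B. Morrey, On the analyticity of the solutions of analytic non-linear elliptic systems of partial differential equations I, *Amer. J. Math.* 80 (1958).

[Ne] R. Neumayer, A strong form of the quantitative Wulff inequality, *SIAM J. Math. Anal.* 48 (2016); arXiv:1503.06705.

[Vi] E. G. Virga, Drops of nematic liquid crystals, *Arch. Ration. Mech. Anal.* 107 (1989).
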